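\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Second-order asymptotics for solid partitions with bounded parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $k\geq 2$, and let $s_k(n)$ be the number of solid partitions of $n$ in which no part exceeds $k$. We prove that
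\[
\log s_k(n)=3\big(k\zeta(3)/4\big)^{1/3}n^{2/3}-c_k\,n^{1/9}+O\big(n^{1/9-\delta}\big)
\]
for a constant $c_k\in(0,\infty)$ and an explicit $\delta>0$. The second term comes from the probability that $k$ independent random plane partitions are nested. We show that the cost of nesting is paid along the boundary of the frozen region, and we identify $c_k$ through the ground state energy of an ordered array of Brownian particles. When $k=2$, the constant is an explicit multiple of the rate at which one Airy line ensemble fails to stay above an independent copy.
\end{abstract}

\maketitle

\section{Introduction}

Ordinary and plane partitions are counted by the product formulas of Euler and MacMahon, and their asymptotics have long been understood (for plane partitions, see Wright \cite{Wri}). A {\it solid partition} of $n$ is a three-dimensional array of non-negative integers which sums to $n$ and is weakly decreasing in each index. MacMahon \cite[Art.~424]{Mac} considered a product formula for solid partitions with a bound on the largest part. When the bound is removed, it becomes his conjectured formula for all solid partitions, which fails at $n=6$ \cite{ABMM}. No replacement has been found.

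Attention has therefore turned to asymptotics. The logarithm of the number of solid partitions of $n$ has order $n^{3/4}$ \cite{BPA}. The leading constant has been estimated numerically \cite{DG} and bounded rigorously \cite{Yel}, and its existence is the subject of the recent preprint \cite{Log}. These rigorous results concern the first term only.

In this paper we return to the problem with bounded parts and determine the second term, including its constant. Let $s_k(n)$ count the solid partitions of $n$ whose parts are at most $k$. For each fixed $k\geq2$, Theorem~\ref{thmcount} gives
\[
\log s_k(n)=3\big(k\zeta(3)/4\big)^{1/3}n^{2/3}-\big(c_k+o(1)\big)\,n^{1/9},\qquad 0<c_k<\infty,
\]
with a power saving in the error. For $k=1$, the second term is only logarithmic.

Here is an informal account of where the new term comes from. The level sets of a solid partition with parts at most $k$ are nested plane partitions $\pi^1\supseteq\cdots\supseteq\pi^k$. We thus ask how likely $k$ independent plane partitions, each sampled with weight $e^{-\e|\pi|}$, are to be nested. (For ordinary partitions, MacMahon's formula shows that this probability has order $\e^{k(k-1)/2}$.) A random plane partition is a surface of linear size $\e^{-1}$, with a curved part that meets three flat facets along three arcs \cite{CK,OR}. Ferrari and Spohn \cite{FS03} showed that each arc fluctuates like an Airy process, with correlation length $\e^{-2/3}$. An arc therefore consists of about $\e^{-1/3}$ nearly independent stretches, and one may guess that keeping the surfaces in order costs a constant on each. Since $n$ has order $\e^{-3}$, this suggests the exponent $1/9$.

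Two difficulties stand in the way of an asymptotic formula. The first is that nesting constrains the whole surface, and not just its edge. Heights in the curved part fluctuate unboundedly, so it is not clear that the cost per stretch is finite, let alone convergent. The second is that the nested measure has no known determinantal structure.

We treat both by resampling. We remove about $M$ outer layers from each surface and redraw them given what remains. Monotonicity and a Brownian approximation then show that the normalized cost of nesting is within $O(M^{-1/6})$ of an eigenvalue which depends on $M$ but not on $\e$. The cost, on the other hand, depends on $\e$ but not on $M$. Because the comparison holds for a wide range of $M$ at each $\e$, both quantities must converge.

The Brownian system that appears is built from known pieces. One Brownian path above a wall, penalized by its area, gives the diffusion of \cite{FS05}. Ordered families of such paths were obtained from random walks by Ioffe, Velenik and Wachtel \cite{IVW}. Ferrari and Shlosman \cite{FSh} used these families as a model for the layers at a facet edge and proved that the top path converges to the Airy process. Dimitrov and Serio \cite{DS} extended this to the Airy line ensemble, which was constructed by Corwin and Hammond \cite{CH}. We need $k$ such families, ordered with respect to one another as well.

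\subsection{Outline}
Section~\ref{secdef} gives definitions and states the basic lemmas. Section~\ref{secmain} states the results and derives the nesting probability from one technical estimate, Proposition~\ref{propmain}. Section~\ref{seccons} deduces the formula for $s_k(n)$ and the description in terms of the Airy line ensemble. Proposition~\ref{propmain} is proved in Section~\ref{sectech}, and the basic lemmas in Section~\ref{seclem}.

\section{Definitions and basic lemmas}\label{secdef}

\subsection{Parameters}
We fix $k\geq2$. Constants $c,C$ and implied constants depend only on $k$. We write $\N=\{1,2,\ldots\}$, $[L]=\{1,\ldots,L\}$ and $\one=(1,1,1)$. Throughout, $q=e^{-\e}$ with $\e$ sufficiently small, and $M,m$ are integers with
\begin{equation}\label{range}
\e^{-1/1000}\leq M\leq\e^{-1/500},\qquad 0\leq m\leq M.
\end{equation}
Only Theorem~\ref{thmairy} needs $m\neq0$. Set
\[
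\Lambda=\lceil\log^2(1/\e)\rceil,\quad L=\lceil\Lambda/\e\rceil,\quad \rho=M^{-3/10},\quad j=\lceil M^{1/12}\rceil,\quad \ell_a=M-(k-a)j\quad(a\in[k]).
\]
The location of an arc and the scale of its fluctuations will be given by
\[
g(t)=\sum_{x\in\Z+\frac12,\ x>|t|}p_x,\qquad p_x=\frac1{1+e^{\e|x|/2}},\qquad h(t)=\big(4\e\cosh^2(\e t/4)\big)^{-1/3}.
\]
Note that $\e h(t)^3=p_t(1-p_t)$ and $g\asymp h^3$. Let $t_*$ be the largest integer with $h(t_*)\geq\e^{-1/12}$. Then $t_*=o(L)$, and $h\geq M^{41}$ on $[-t_*,t_*]$. Finally, put
\[
\Theta=\frac\e2\int_\R h(t)\,dt=\beta\e^{-1/3},\qquad \beta=\frac{2^{1/3}\sqrt\pi\,\Gamma(1/3)}{\Gamma(5/6)}.
\]

\subsection{The Brownian array}
Let $-\omega_1>-\omega_2>\cdots$ be the zeros of the Airy function. The Dirichlet operator $-d^2/dx^2+x$ on $(0,\infty)$ has eigenvalues $\omega_i$ and orthonormal eigenfunctions $\varphi_i(x)=\Ai(x-\omega_i)/|\Ai'(-\omega_i)|$. Recall that
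\begin{equation}\label{zeros}
\omega_i=(3\pi i/2)^{2/3}+O(i^{-1/3}),\qquad \omega_{i+1}-\omega_i\asymp i^{-1/3},\qquad \Ai'(-\omega_i)^2\asymp i^{1/3}.
\end{equation}
The {\it energy} of an open set in Euclidean space is the lowest Dirichlet eigenvalue on it of $-\Delta+\Sigma(x)$, where $\Sigma(x)$ is the sum of the coordinates. By antisymmetrization, the chamber $\{x_1>\cdots>x_\ell>-b\}$ has energy $\sum_{i\leq\ell}(\omega_i-b)$.

\begin{definition}\label{defgamma}
For $I\subseteq[M]$ and $u\in\R$, let $k\sum_{i\leq M}\omega_i+\gamma_M(I,u)$ be the energy of the set of $(x^a_i)\in\R^{k\times M}$ such that
\[
x^a_1>\cdots>x^a_M>0\quad(a\in[k]),\qquad x^a_i>x^{a+1}_i-u\quad(a<k,\ i\in I).
\]
We abbreviate $\gamma_{M,m}=\gamma_M(\{m+1,\ldots,M\},M^{-1/4})$.
\end{definition}
Thus $\gamma_M(I,u)$ is non-negative, increasing in $I$ and decreasing in $u$, and $\gamma_{m,m}=0$. These numbers are defined for every $M\geq1$ and do not involve $\e$.

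\subsection{Plane partitions, cores and shells}
Young diagrams and plane partitions are finite order ideals of $\N^2$ and $\N^3$. We have
\[
S_k(q):=\sum_ns_k(n)q^n=\sum_{\pi^1\supseteq\cdots\supseteq\pi^k}q^{|\pi^1|+\cdots+|\pi^k|}.
\]
Let $\mu_\e(\pi)=q^{|\pi|}/S_1(q)$. MacMahon's formula $S_1(q)=\prod_n(1-q^n)^{-n}$ gives
\begin{equation}\label{macmahon}
\log S_1(q)=\zeta(3)\e^{-2}+O(\log\tfrac1\e),\quad \EE|\pi|=2\zeta(3)\e^{-3}+O(\e^{-1}),\quad {\rm Var}\,|\pi|=O(\e^{-4}).
\end{equation}

We identify a Young diagram $\sigma$ with the path $\sigma(t)=\#\{(x_1,x_2)\in\sigma:x_2-x_1=t\}$, $t\in\Z$. Inclusion of diagrams is then the pointwise order. Let $d_i$ be the path of the layer $\{(x_1,x_2):(x_1,x_2,i)\in\pi\}$, and define the {\it height function}
\[
H_\pi(t,y)=\#\{i\geq1:d_i(t)-i\geq y\}.
\]
For integers $t,y$, this is the third coordinate of the last point of $\hat\pi:=\pi\cup(\Z^3\setminus\N^3)$ on the line $\{x_2-x_1=t,\ \min(x_1,x_2)-x_3=y\}$, which is parallel to $\one$. We call $\pi$ {\it $r$-rigid} if $|H_\pi-\EE H|\leq r$ everywhere, the mean being taken under $\mu_\e$. This notion is symmetric in the three coordinates.

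\begin{definition}
A {\it column} of $\ell$ paths over a diagram $F$, its {\it floor}, is a chain of diagrams $\sigma_1\supseteq\cdots\supseteq\sigma_\ell\supseteq F$. An {\it array} over $F^1,\ldots,F^k$ consists of a column $(\sigma^a_i)_{i\leq M}$ over each $F^a$, subject to the {\it cross constraints} $\sigma^a_i\supseteq\sigma^{a+1}_i$ for $a<k$ and $i>m$. We weight either object by $q$ to the total size of its paths, and write $W_\ell(F)$ and $Z(F^1,\ldots,F^k)$ for the total weights. A superscript $\square$ restricts all diagrams to $[L]^2$.
\end{definition}

The {\it $\ell$-core} of $\pi$ is $\{x\in\N^3:x+\ell\one\in\pi\}$. The {\it shadows} $F_1(\lambda),F_2(\lambda),F_3(\lambda)$ of a plane partition $\lambda$ are its projections to the coordinate planes. The {\it shell weight} $\Sh_\ell(\lambda)$ is the sum of $q^{|\pi|-|\lambda|}$ over all $\pi$ with $\ell$-core $\lambda$.

Let $\pi$ have $\ell$-core $\lambda$, where $\ell\leq M$. Its points with exactly one coordinate at most $\ell$ form, after translation, three columns of $\ell$ paths over the shadows of $\lambda$. Its points with two or more such coordinates form the {\it frame}, and all possible frames together have weight at most $2^{\ell^3}(1-q)^{-3\ell^2}$. Conversely, suppose that $\lambda\subseteq[L]^3$. Then any three columns in $[L]^2$ over its shadows yield a plane partition when we add the {\it full frame}, which consists of all points of $[\ell+L]^3$ with two or more coordinates at most $\ell$. Hence, for such $\lambda$,
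\begin{equation}\label{shell}
e^{-CM^3}\prod_{e=1}^3W^\square_\ell(F_e(\lambda))\leq\Sh_\ell(\lambda)\leq e^{CM^3}\prod_{e=1}^3W_\ell(F_e(\lambda)).
\end{equation}

\begin{definition}
Let $M/2\leq\ell\leq M$. A diagram $F\subseteq[L]^2$ is {\it $\ell$-typical} if $|F(t)-g(t)+\omega_\ell h(t)|\leq\rho h(t)/2$ whenever $|t|\leq t_*$.
\end{definition}

\subsection{Monotonicity and rigidity lemmas}
We will often use the {\it four functions theorem} \cite{AD}: if non-negative functions on a countable distributive lattice satisfy $f_1(x)f_2(y)\leq f_3(x\vee y)f_4(x\wedge y)$ for all $x,y$, then $\sum f_1\sum f_2\leq\sum f_3\sum f_4$. The next three lemmas are proved in Section~\ref{seclem}.

\begin{lemma}\label{lemcouple}
Consider two random columns, or two random arrays, on a finite time interval, with the same prescribed endpoint values and with weights $q^{\rm size}$. If corresponding floors differ everywhere by at most $r\in\N$, then there is a coupling in which corresponding paths differ everywhere by at most $r$.
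\end{lemma}

\begin{lemma}\label{lemrigid}
With $\mu_\e$-probability at least $1-e^{-c\Lambda}$, $\pi$ is $\Lambda$-rigid and lies in $[L]^3$.
\end{lemma}

\begin{lemma}\label{lemtypical}
If $\pi$ is $(2k+1)\Lambda$-rigid and $M/2\leq\ell\leq M$, then the shadows of its $\ell$-core are $\ell$-typical. This holds even with $\rho/3$ in place of $\rho/2$.
\end{lemma}

\section{Main results}\label{secmain}

\begin{theorem}\label{thmnest}
For each $k\geq2$, the limit $\kappa_k=\lim_{M\to\infty}\gamma_{M,0}$ exists and lies in $(0,\infty)$, and $\gamma_{M,0}=\kappa_k+O(M^{-1/6})$. As $\e\to0$,
\[
\mu_\e^{\otimes k}\big(\pi^1\supseteq\cdots\supseteq\pi^k\big)=\frac{S_k(q)}{S_1(q)^k}=\exp\Big\{-3\beta\kappa_k\,\e^{-1/3}+O\big(\e^{-1/3+1/3000}\big)\Big\}.
\]
\end{theorem}

\begin{theorem}\label{thmcount}
For each $k\geq2$, as $n\to\infty$,
\[
\log s_k(n)=3\Big(\frac{k\zeta(3)}4\Big)^{1/3}n^{2/3}-3\beta\kappa_k\Big(\frac n{2k\zeta(3)}\Big)^{1/9}+O\big(n^{1/9-1/9000}\big).
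\]
\end{theorem}

\begin{theorem}\label{thmairy}
Let $\A$ and $\A'$ be independent stationary Airy line ensembles. Then
\[
\kappa_2=\lim_{m\to\infty}\lim_{\tau\to\infty}-\frac1\tau\log\PP\Big(\A_i(t)>\A'_i(t)\text{ for all }i\leq m\text{ and }t\in[0,\tau]\Big).
\]
\end{theorem}

We have not optimized the error exponents, and we know no closed form for $\kappa_k$. We expect the analogue of Theorem~\ref{thmairy} for $k\geq3$, but do not prove it.

\subsection{The main estimate and the idea of the proof}
All three theorems rest on the following comparison, which is proved in Section~\ref{sectech}.

\begin{proposition}\label{propmain}
Assume \eqref{range}. If every $F^a$ is $M$-typical, then
\begin{equation}\label{mainup}
Z(F^1,\ldots,F^k)\leq\exp\big\{-\Theta\gamma_{M,m}+C\Theta M^{-1/6}\big\}\prod_aW^\square_M(F^a).
\end{equation}
If $F^a$ is $\ell_a$-typical for each $a$, then
\begin{equation}\label{mainlow}
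Z^\square(F^1,\ldots,F^k)\geq\exp\big\{-\Theta\gamma_{M,m}-C\Theta M^{-1/6}\big\}\prod_aW_{\ell_a}(F^a).
\end{equation}
\end{proposition}

For an upper bound on the nesting probability, we show that nested surfaces remain rigid, and apply \eqref{mainup} to their outer layers. For a lower bound, we strip $\ell_a$ layers from the $a$-th of $k$ independent surfaces. Since $\ell_{a+1}-\ell_a=j$ exceeds the height fluctuations, the cores are then nested automatically. We regrow $M$ layers on every core. By \eqref{mainlow}, the extra $M-\ell_a$ layers cost almost nothing.

\subsection{The probability of nesting}
Let $\mathcal N$ be the event that the $m$-cores of $\pi^1,\ldots,\pi^k$ are nested, and let $P_m(\e)=\mu_\e^{\otimes k}(\mathcal N)$.

\begin{lemma}\label{lemcond}
Given $\mathcal N$, all of the $\pi^a$ are $(2k+1)\Lambda$-rigid with probability at least $1/2$.
\end{lemma}
\begin{proof}
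For $r\in\Z^k$, let $\mathcal N_r$ be the set of tuples $(\hat\pi^a+r_a\one)_{a\leq k}$ whose intersections with $(m+\N)^3$ are nested. Give such a tuple the weight $q^{\sum|\pi^a|}$, and let $\nu_r$ be the normalized measure. Then $\nu_0$ is the conditional law in question.

Suppose that $r\leq r'$, $A\in\mathcal N_r$ and $A'\in\mathcal N_{r'}$. The componentwise intersection lies in $\mathcal N_r$, the componentwise union lies in $\mathcal N_{r'}$, and the product of the two weights is unchanged. By the four functions theorem, $\nu_{r'}$ stochastically dominates $\nu_r$.

Take $r^+_a=2(k-a)\Lambda$ and $r^-_a=-2a\Lambda$, so that $r^-\leq0\leq r^+$. Translation by $\one$ adds one to the height function. Hence every tuple of $\Lambda$-rigid plane partitions satisfies the constraints of both $\mathcal N_{r^+}$ and $\mathcal N_{r^-}$. By Lemma~\ref{lemrigid}, such tuples have probability $1-o(1)$ under $\nu_{r^\pm}$, and their translated heights are within $(2k+1)\Lambda$ of $\EE H$. The lemma follows because $\nu_0$ lies between $\nu_{r^-}$ and $\nu_{r^+}$.
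\end{proof}

\begin{proposition}\label{propsqueeze}
Under \eqref{range}, $\big|(3\Theta)^{-1}\log P_m(\e)+\gamma_{M,m}\big|\leq CM^{-1/6}$.
\end{proposition}
\begin{proof}
For a tuple $\lambda=(\lambda^a)$ of cores, write $|\lambda|=\sum_a|\lambda^a|$ and $F_e(\lambda)=(F_e(\lambda^a))_{a\leq k}$.

On $\mathcal N$, the columns outside the $M$-cores form three arrays. By Lemmas~\ref{lemcond} and~\ref{lemtypical}, at the expense of a factor $2$ we may sum only over cores with $M$-typical shadows. Summing over frames, and then using \eqref{mainup} and \eqref{shell}, we find that
\[
P_m(\e)S_1(q)^k\leq e^{CM^3}\sum_\lambda q^{|\lambda|}\prod_eZ(F_e(\lambda))\leq e^{-3\Theta\gamma_{M,m}+C\Theta M^{-1/6}}\sum_\lambda q^{|\lambda|}\prod_a\Sh_M(\lambda^a).
\]
The last sum is at most $S_1(q)^k$. This is the upper bound on $P_m(\e)$.

Now let $\pi^1,\ldots,\pi^k$ be $\Lambda$-rigid, and let $\lambda^a$ be the $\ell_a$-core of $\pi^a$. Since $j\geq2\Lambda$, we have $\lambda^1\supseteq\cdots\supseteq\lambda^k$. Lemma~\ref{lemtypical}, \eqref{mainlow} and \eqref{shell} give
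\begin{equation}\label{regrow}
\prod_eZ^\square(F_e(\lambda))\geq e^{-3\Theta\gamma_{M,m}-C\Theta M^{-1/6}}\prod_a\Sh_{\ell_a}(\lambda^a).
\end{equation}
Choose any three arrays in $[L]^2$ over the shadows, and add full frames. The result is a tuple in $\mathcal N$ whose $M$-cores are the $\lambda^a$; we call it a {\it regrown} tuple. It determines $\lambda$ and the three arrays. Multiply \eqref{regrow} by $q^{|\lambda|}$ and sum over all $\lambda$ that arise in this way. The left side is at most $e^{CM^3}P_m(\e)S_1(q)^k$. On the right, $\sum_\lambda q^{|\lambda|}\prod_a\Sh_{\ell_a}(\lambda^a)\geq S_1(q)^k/2$ by Lemma~\ref{lemrigid}. This is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmnest}]
Let $M$ be large and $m\leq M\leq M'\leq M^2$. With $\e=M^{-1000}$, both $M$ and $M'$ satisfy \eqref{range}. Two applications of Proposition~\ref{propsqueeze} give $|\gamma_{M,m}-\gamma_{M',m}|\leq CM^{-1/6}$. Summing along $M,M^2,M^4,\ldots$, we obtain, for large $M$,
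\begin{equation}\label{cauchy}
|\gamma_{M,m}-\gamma_{M',m}|\leq CM^{-1/6}\qquad\text{for all }M'\geq M\geq m.
\end{equation}
So $\gamma_{M,0}$ has a finite limit, approached at the stated rate. The asymptotic formula is Proposition~\ref{propsqueeze} with $m=0$ and $M=\lfloor\e^{-1/500}\rfloor$. Positivity of the limit is Proposition~\ref{proppos}.
\end{proof}

\subsection{Positivity of the constant}
\begin{proposition}\label{proppos}
We have $\kappa_k>0$.
\end{proposition}
\begin{proof}
Dropping constraints shows that $\kappa_k\geq\kappa_2$. Suppose then that $k=2$ and $\gamma_{M,0}\to0$. Let $u=M^{-1/4}$, and translate the second column so that the domain is
\[
x_1>\cdots>x_M>0,\qquad y_1>\cdots>y_M>-u,\qquad x_i>y_i\quad(i\leq M).
\]
Its normalized ground state $\psi$ has energy $2\sum_{i\leq M}\omega_i-Mu+\gamma_{M,0}$. This energy is a sum of contributions from the coordinates, and any ordered chain of coordinates contributes at least the energy of its chamber.

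We split the coordinates into two chains in two ways. The first uses $(x_1,\ldots,x_M)$ and $(y_1,\ldots,y_M)$. The second uses $(x_2,\ldots,x_M)$ and $(x_1,y_1,\ldots,y_M)$. In each case we subtract the lower bound for the latter chain. Since $\omega_{M+1}\geq\omega_M$, the former chain contributes at most $\sum_{i\leq\ell}\omega_i+u+\gamma_{M,0}$, where $\ell\in\{M,M-1\}$ is its length.

Fix either of these two chains of $x$'s. Extend $\psi$ antisymmetrically in its coordinates, normalize, and let $D$ be the one-particle density matrix on $L^2(0,\infty)$. Then $0\leq D\leq1$ and $\Tr D=\ell$. With $D_i=\langle\varphi_i,D\varphi_i\rangle$, the chain contributes $\sum_i\omega_iD_i$. Therefore
\begin{equation}\label{occupation}
\sum_i|\omega_i-\omega_M|\,\big|D_i-1_{\{i\leq M\}}\big|\leq u+\gamma_{M,0}\to0.
\end{equation}
Let $P$ project onto the span of $\varphi_1,\ldots,\varphi_M$, and let $\chi$ be the indicator of $(\omega_M,\infty)$. We have $\|(D^{1/2}-P)\varphi_i\|^2\leq|D_i-1_{\{i\leq M\}}|$. For $r\in(0,1)$, \eqref{zeros} shows that the sum of $\|\chi\varphi_i\|^2$ over those $i$ with $|\omega_i-\omega_M|<r$ is at most $Cr+o(1)$. Treating the remaining $i$ by \eqref{occupation}, we get
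\[
\|\chi(D^{1/2}-P)\|_{\rm HS}\leq\big(Cr+o(1)\big)^{1/2}+\big(o(1)/r\big)^{1/2}.
\]
This norm thus tends to zero. From \eqref{zeros} and the decay of $\Ai$, we also have $\|\chi P\|_{\rm HS}\leq C$. Moreover $\|\chi P\|\geq c$, because each of the order $M^{1/3}$ functions $\varphi_i$ with $0\leq\omega_M-\omega_i\leq1$ has inner product at least $cM^{-1/6}$ with the indicator of $(\omega_M,\omega_M+1)$.

Under the density $\psi^2$, the mean number of coordinates of the chain that exceed $\omega_M$ is $\Tr\chi D=\|\chi P\|_{\rm HS}^2+o(1)$. Subtracting the results for the two chains gives $\PP(x_1>\omega_M)\to0$. On the other hand, for the longer chain, $\chi D\chi$ is unchanged if we multiply the antisymmetric function by the indicator of $\{\max_ix_i>\omega_M\}$. The product is antisymmetric and has squared norm $\PP(x_1>\omega_M)$. Hence $\PP(x_1>\omega_M)\geq\|\chi D\chi\|\geq c^2-o(1)$, a contradiction.
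\end{proof}

\section{Consequences of the nesting estimate}\label{seccons}

\subsection{Solid partitions of a given size}
The fluctuations of $\e|\pi|$ have order $\e^{-1}$, which is much larger than our second term. To reach a prescribed size, we will move the regrown tuple across that size in small steps.

We use a standard form of the RSK correspondence (see \cite{Pak}). It is a bijection from finitely supported matrices $(w_{xy})_{x,y\geq1}$ of non-negative integers to plane partitions, with $|\pi|=\sum(x+y-1)w_{xy}$. The $t$-th diagonal slice of $\pi$ is the RSK shape of the matrix with its first $|t|$ columns (if $t\geq0$) or rows (if $t<0$) deleted. By Greene's theorem \cite{Gre}, the first $r$ rows of a shape have the size of a largest union of $r$ increasing subsequences, and likewise for columns and decreasing subsequences. Changing one entry by one therefore changes each row and each column of each slice by at most one.

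\begin{proof}[Proof of Theorem~\ref{thmcount}]
Let $\e=(2k\zeta(3)/n)^{1/3}$, which minimizes $k\zeta(3)\e^{-2}+\e n$. The minimum is the first term in the theorem. The upper bound follows from $s_k(n)\leq q^{-n}S_k(q)$, Theorem~\ref{thmnest} and \eqref{macmahon}.

For the lower bound take $m=0$ and $M=\lfloor\e^{-1/500}\rfloor$. Let $\e'$ run over a grid of spacing $\e^4$ in $[\e-M^2\e^2,\e+M^2\e^2]$; this grid has $o(\e^{-3})$ points. Using independent standard exponentials $E^a_{xy}$, let $\pi^a(\e')$ correspond to the matrix $\lfloor E^a_{xy}/(\e'(x+y-1))\rfloor$. For each $\e'$ these are $k$ independent samples of $\mu_{\e'}$.

Call $\e'$ {\it good} if all $k$ samples lie in $[L]^3$ and are $\Lambda$-rigid for $\mu_{\e'}$. The proofs of Lemmas~\ref{lemrigid} and~\ref{lemtypical} apply at $\e'$ with the same $\Lambda,L,M$ and $t_*$. So all grid points are good with probability $1-o(1)$. Replacing $\e'$ by $\e$ changes $g-\omega_\ell h$ by $O(M^2)=o(\rho h)$ on $[-t_*,t_*]$. Hence, at a good point, the $\ell_a$-cores are nested and have $\ell_a$-typical shadows for the parameter $\e$. At such a point we form a regrown tuple by sampling three independent arrays in $[L]^2$ with weights $q^{\rm size}$. Let $V(\e')$ be its total size.

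Between neighbouring grid points, the number of matrix entries that change is a sum of independent indicators with total mean $O(\e)$. No entry changes by more than one unless some $E^a_{xy}$ exceeds $(x+y-1)/(2\e^2)$. With probability $1-o(1)$, therefore, every step consists of at most ten unit changes. In a step between good points, the paths of the shadows then move by at most ten, and the sizes of the cores change by $O(ML)$. By Lemma~\ref{lemcouple}, we may couple successive arrays so that $V$ too changes by $O(ML)\leq\e^{-5/4}$.

At good points, $V(\e')=\sum_a|\pi^a(\e')|+O(ML^2)$, and $ML^2=o(M^2\e^{-2})$. By \eqref{macmahon} and Chebyshev's inequality, with probability $1-o(1)$ we have $V>n$ at one end of the grid and $V<n$ at the other. Consequently there is a deterministic grid point $\e'$ with
\begin{equation}\label{hit}
\PP\big(\e'\text{ is good and }n-\e^{-5/4}\leq V(\e')\leq n\big)\geq\e^3.
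\end{equation}

The old and the new shells have size $O(ML^2)$, so exchanging $\e'$ and $\e$ alters their weights by a factor $e^{O(M^3\Lambda^2)}$. By \eqref{regrow}, the probability of producing any one tuple of size $V$ at $\e'$ is thus at most
\[
S_1(e^{-\e'})^{-k}\exp\big\{-\e'V+3\Theta\kappa_k+C\Theta M^{-1/6}\big\}.
\]
The sequence $s_k$ is non-decreasing, as we see by lengthening the first row of $\pi^1$. So \eqref{hit} implies that
\[
\log s_k(n)\geq k\zeta(3)(\e')^{-2}+\e'n-3\Theta\kappa_k-C\Theta M^{-1/6}-C\e^{-1/4}.
\]
The sum of the first two terms is at least its value at $\e$, which completes the proof.
\end{proof}

\subsection{Keeping two Airy line ensembles in order}
Let $Y=(Y_1,\ldots,Y_M)$ be the stationary diffusion obtained by the ground state transform of $-\Delta+\Sigma(x)$ on $\{x_1>\cdots>x_M>0\}$. We use the following known facts.
\begin{enumerate}
\item As $M\to\infty$, the top curves of $Y-\omega_M$ converge in law, locally uniformly, to those of $\A$ \cite{DS}.
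\item $Y$ is a scaling limit of ordered area-tilted random walks \cite{IVW}. For log-concave steps, these satisfy the FKG inequality. Hence $Y$ and $\A$ are positively associated.
\item Given the other curves and their own endpoints, the top $M$ curves of $\A(t)-t^2$ on an interval are Brownian bridges of variance two, conditioned to avoid one another and the next curve \cite[Theorem~3.1]{CH}. Such laws increase with the endpoints and with the lower barrier \cite[Lemmas~2.6 and~2.7]{CH}. By the Cameron--Martin formula, $Y(t)-t^2$ has the same description with barrier $-t^2$.
\item $\sup_{t\in[0,1]}|\A_{M+1}(t)+\omega_M|\to0$ in probability. At a fixed time, this follows from the logarithmic variance of the Airy counting function \cite{Sos}. The supremum is handled by the modulus of continuity in \cite{Wu}, which is uniform in the index of the curve.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmairy}]
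The inner limit, which we call $\theta_m$, exists by association and stationarity. Let $Y'$ be an independent copy of $Y$. By the Feynman--Kac formula and the spectral theorem, the probability that $Y_i>Y'_i-u$ on $[0,\tau]$ for all $i\in I$ is at most $e^{-\tau\gamma_M(I,u)}$, and has exponential rate exactly $\gamma_M(I,u)$. These events increase in $Y$ and decrease in $Y'$, so they are positively correlated. With $u=M^{-1/4}$ and $m$ large, this gives
\[
\gamma_{M,0}\leq\gamma_M([m],u)+\gamma_{M,m}\leq\gamma_M([m],u)+Cm^{-1/6},
\]
where we used \eqref{cauchy} and $\gamma_{m,m}=0$. The event in the theorem is open, so letting $M\to\infty$ and using fact (1) gives $\theta_m\geq\kappa_2-Cm^{-1/6}$.

For the converse fix $r>0$. Let $G$ be the event that $\A_{M+1}\geq-\omega_M-r$ and $\A'_{M+1}\leq-\omega_M+r$ on $[-1,\tau+1]$, and that $\A'_1\leq0$ at both ends of this interval. By facts (2) and (4), $\PP(G)\geq ce^{-\delta_M(\tau+3)}$, where $\delta_M\to0$. On $G$, fact (3) gives two comparisons. The top $M$ curves of $\A$ dominate $Y-\omega_M-2r$ conditioned on $Y_1\leq r$ at both ends. Those of $\A'$ are dominated by $Y'-\omega_M+r$ conditioned on $Y'_M\geq\omega_M$ at both ends. These endpoint conditions do not affect exponential rates on $[0,\tau]$, because transition densities and ground states are positive. Therefore
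\[
\theta_m\leq\delta_M+\gamma_M([m],-3r)\leq\delta_M+\gamma_{M,0}+m(u+3r).
\]
The second inequality comes from translating $x^1_1,\ldots,x^1_m$ upwards by $u+3r$. Letting $M\to\infty$ and then $r\to0$ gives $\theta_m\leq\kappa_2$.
\end{proof}

\section{Weights of columns and arrays over typical floors}\label{sectech}

We now prove Proposition~\ref{propmain}. We first express the weights through random walks with an area penalty, and cut time into blocks. On a block with flat floors, the weight is given by a Brownian energy. The four functions theorem and Lemma~\ref{lemcouple} then allow us to pass to rough floors.

\subsection{Random walks and blocks}
For a diagram $\sigma$ and $x\in\Z+\frac12$, let $\xi_x=|\sigma(x+\frac12)-\sigma(x-\frac12)|\in\{0,1\}$, and put $X=\sigma-g$. We have both $|\sigma|=\sum_x|x|\xi_x$ and $|\sigma|=\sum_t\sigma(t)$. Using each expression for half of the weight, we obtain
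\begin{equation}\label{gauge}
q^{|\sigma|}=C_\e\prod_xp_x^{\xi_x}(1-p_x)^{1-\xi_x}\,\exp\Big\{-\frac\e2\sum_tX(t)\Big\}.
\end{equation}
Here $\log C_\e=\sum_xf(\e|x|/2)$ with $f(s)=\log(1+e^{-s})-s/(1+e^s)$. Since $f$ has bounded variation and $\int_0^\infty f=0$, we have $\log C_\e=O(1)$. Under the product measure in \eqref{gauge}, the increments $\pm(\xi_x-p_x)$ of $X$ are independent and centred, with variance $\e h(x)^3$.

Split $[-t_*,t_*]$ at integer times into blocks, each with {\it duration} $T=\frac\e2\sum_th(t)$ in $[M^{16},3M^{16}]$. There are $O(\Theta M^{-16})$ blocks, and their durations sum to $\Theta+O(\e^{-1/12})$. Within a block, $h(t)$ varies by a factor $1+O(M^{-25})$, and we write $h$ for its initial value.

A {\it system} is an array, or a single column with a label $a\in[k]$ and $\ell\in[M/2,M]$ paths. Put $v^a_i=\ell+1-i+k-a$, where $\ell=M$ for an array. At each end $t$ of a block, the {\it reference values} are the lattice values of $X^a_i(t)$ nearest to $3h(t)v^a_i$. We write $z$ for the values of all paths at both ends of a block, and $z^*$ for the reference values.

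The {\it block weight} $Q(z)$ is the expectation, for independent walks started according to $z$, of $\exp\{-\frac\e2\sum_{a,i,t}X^a_i(t)\}$ on the event that they obey all constraints of the system and end according to $z$. The final time of the block is omitted from the sum.

\subsection{Flat floors}
A {\it flat system} on a block has floors $X^a_\ell\geq-b_ah$ with $b_a\in[0,M]$. In a flat array we also allow a {\it margin} $s\in[-1,1]$, meaning that the cross constraints read $X^a_i\geq X^{a+1}_i+sh$. Let $\Omega$ be the open convex set which these constraints define for $X/h$, and let $E$ be its energy. The set $\Omega$ contains the unit cube centred at $3v$, and $\Sigma(x)\geq-kM^2$ on $\Omega$. Hence $|E|\leq CM^2$; in particular, $\gamma_{M,m}\leq CM^2$.

\begin{lemma}\label{lemflat}
For a flat system, $Q(z)\leq e^{-TE+CM^{15}}$ for every $z$, and $Q(z^*)\geq e^{-TE-CM^{15}}$.
\end{lemma}
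\begin{proof}
Let $\eta=M^{-4}$. We use Sakhanenko's theorem \cite{Sak} in the following form. Partial sums $S_i$ of independent centred variables bounded by one, with variances $V_i={\rm Var}\,S_i$, can be coupled with a standard Brownian motion so that $\PP(\max_{i\leq n}|S_i-B(V_i)|>y)\leq C(1+V_n^{1/2})e^{-cy}$, with absolute constants.

Measure time by accumulated variance divided by $2h^2$. In this clock, $X/h$ stays coordinatewise within $\eta/3$ of a Brownian motion $B$ with generator $\Delta$, except on an event of probability $e^{-cM^{37}}$. The floors bound the area weight by $e^{CM^{18}}$, so this event is negligible. The block lasts for time $T'=T(1+O(M^{-25}))$. The area term is the time integral of $\Sigma(X/h)$ against a density $1+O(M^{-25})$.

Let $\mathcal H_\pm=-\Delta+(1\pm\eta)\Sigma(x)$ on $\Omega$. Since $|\Sigma|\leq\Sigma+CM^2$, their lowest eigenvalues are $E_\pm=E+O(M^{-2})$. Note also that adding $\eta v$ to a point improves each constraint by at least $\eta$, and changes $\Sigma$ by $O(M^{-2})$.

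{\it Upper bound.} If $X$ obeys the constraints and the coupling succeeds, then $B+\eta v$ stays in $\Omega$. Up to the negligible event, $Q(z)$ is thus at most $e^{CM^{14}}\sup_x(e^{-T'\mathcal H_-}1)(x)$, and
\[
(e^{-T'\mathcal H_-}1)(x)\leq\|e^{-\mathcal H_-}(x,\cdot)\|_2\;e^{-(T'-2)E_-}\;\|e^{-\mathcal H_-}1\|_2.
\]
The kernel of $e^{-\mathcal H_-}$ is at most $e^{CM^2}$ times the free heat kernel. Ignoring the killing also gives $(e^{-\mathcal H_-}1)(x)\leq e^{CM-(1-\eta)\Sigma(x)}$. Both norms are therefore at most $e^{CM^2}$, which proves the upper bound.

{\it Lower bound.} Remove a window of duration about $M^{-10}$ from each end of the block, leaving a middle part of duration $T''$. By Markov's inequality, the squared ground state of $\mathcal H_+$ has half of its mass in $U=\{x\in\Omega:\max x^a_i\leq CM^2\}$. So the operator $1_Ue^{-T''\mathcal H_+}1_U$ has norm at least $e^{-T''E_+}/2$. Its kernel is symmetric and non-negative, so by Schur's test there is an $x\in U$ with $(e^{-T''\mathcal H_+}1_U)(x)\geq e^{-T''E_+}/4$.

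Start the walks on the middle part at the lattice point nearest to $h(x+3\eta v)$. By the coupling, weight at least $e^{-TE-CM^{14}}$ is carried by paths for which $X/h$ obeys every constraint with room $\eta$ to spare and ends with coordinates $O(M^2)$.

It remains to join such a path to $z^*$ across the two windows. By convexity, it is enough that each walk reaches its exact target while staying within $\eta h/3$ of a straight line. Over a window, a walk has variance $V\asymp h^2M^{-10}$ and must move by $y=O(M^2h)$. Tilt its steps exponentially, with a parameter $\vartheta=O(M^{12}/h)$, so that the mean displacement is $y$. The mean path is then within $O(\vartheta^2V)=O(M^{14})$ of the line. By Bernstein's maximal inequality, the tilted walk strays too far with probability at most $e^{-cM^2}$.

A sum of independent Bernoulli variables whose mean is an integer has that integer as its mode \cite{Dar}. So the tilted walk hits its target with probability at least $1/(2L+1)$. Undoing the tilt costs a factor at least $e^{-\vartheta y}\geq e^{-CM^{14}}$. There are at most $kM$ walks, and the area term in the windows is bounded. The total cost of joining is thus $e^{-O(M^{15})}$.
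\end{proof}

\subsection{Rough floors}
On a block, an $\ell$-typical floor lies between the flat floors with $b=\omega_\ell+\rho$ and $b=\omega_\ell-\rho$. We write $Q^-$ and $Q^+$ for the block weights with these lower and higher floors, and with margin zero.

\begin{lemma}\label{lemfactor}
Consider a system each of whose floors is $\ell'$-typical for some $\ell'\in[M/2,M]$. Its total weight, with or without the restriction to $[L]^2$, is $e^{O(\Theta/M)}\prod_{\rm blocks}Q(z^*)$.
\end{lemma}
\begin{proof}
The logarithm of the weight of a configuration on a block is an affine function of the path values. The four functions theorem therefore gives
\[
Q(z)\,Q^+(z^*)\leq Q^+(z\vee z^*)\,Q(z\wedge z^*),\qquad Q(z\wedge z^*)\,Q^-(z^*)\leq Q(z^*)\,Q^-(z\wedge z^*).
\]
By Lemma~\ref{lemflat}, it follows that $Q(z)\leq e^{CM^{15}}Q(z^*)$ for every $z$.

For the upper bound we use \eqref{gauge}. Since $X\geq-g$, the area weight of one path outside $[-t_*,t_*]$ is at most $e^{C\e^{-1/4}}$. The probabilities of the outside steps sum to at most one, and these steps determine the values at $-t_*$. At the end of each block there are at most $(2L+1)^{kM}$ choices of values, given those at its start. The total weight is thus at most $\prod Q(z^*)$ times a factor $e^{CM^{15}}$ per block and a further factor $e^{CM\e^{-1/4}}$. These factors multiply to $e^{O(\Theta/M)}$.

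For the lower bound, impose the reference values at the ends of all blocks. Continue each path beyond $\pm t_*$ by $\sigma(t)=\min\{\sigma(\pm t_*),(L-|t|)_+\}$. This respects the ordering and the floors, and stays in $[L]^2$. Since $\sigma(\pm t_*)=O(\e^{-1/4})$, each path has outside weight at least $e^{-C\Lambda\e^{-1/4}}$ in \eqref{gauge}. The loss is again $e^{O(\Theta/M)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{propmain}}
By Lemma~\ref{lemfactor}, it suffices to prove each inequality for a single block with boundary values $z^*$, with $T$ in place of $\Theta$. Write $Q_{\rm arr}$ for the block weight of the array, and $Q_{a,\ell}$ for that of the column with label $a$ and $\ell$ paths over $F^a$. The ratio $Q_{\rm arr}/\prod_aQ_{a,M}$ is the probability that $k$ independent columns satisfy the cross constraints.

In a flat array, translate column $a$ upwards by $b_a$. The domain $\Omega$ becomes that of Definition~\ref{defgamma}, with $u$ replaced by $u_a=b_{a+1}-b_a-s$ between columns $a$ and $a+1$. So by Lemma~\ref{lemflat}, the corresponding probability for flat floors is at most $e^{-T\gamma_{M,m}+CM^{15}}$ if all $u_a\leq M^{-1/4}$. It is at least $e^{-T\gamma_{M,m}-CM^{15}}$ if all $u_a\geq M^{-1/4}$.

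Suppose that all floors are $M$-typical. By Lemma~\ref{lemcouple}, each column can be coupled to within $\rho h$ of the flat column with $b_a=\omega_M$. The cross constraints then imply those of the flat array with margin $-2\rho$. For this array $u_a=2\rho\leq M^{-1/4}$, which proves \eqref{mainup}.

Suppose next that $F^a$ is $\ell_a$-typical, and couple with the flat columns having $b_a=\omega_{\ell_a}$. The cross constraints are now implied by those of the flat array with margin $2\rho$. By \eqref{zeros},
\[
u_a=\omega_{\ell_{a+1}}-\omega_{\ell_a}-2\rho=\big(\tfrac23(3\pi/2)^{2/3}+o(1)\big)jM^{-1/3}\geq M^{-1/4}.
\]
Hence
\begin{equation}\label{crosslow}
Q_{\rm arr}\geq e^{-T\gamma_{M,m}-CM^{15}}\prod_aQ_{a,M}.
\end{equation}

Finally, we bound the cost of the extra paths. Write $\ell=\ell_a$. The reference values of a column of $\ell$ paths agree with those of the lowest $\ell$ paths in a column of $M$. Regard the former as a column of $M$ paths whose top $M-\ell$ paths are at $+\infty$ and carry weight one. The maximum of an $M$-column over the higher flat floor and an $\ell$-column over $F^a$ is then an $\ell$-column over the flat floor. Their minimum is an $M$-column over $F^a$. The four functions theorem and Lemma~\ref{lemflat} give
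\[
\frac{Q_{a,M}}{Q_{a,\ell}}\geq\frac{Q^+_{a,M}}{Q^+_{a,\ell}}\geq\exp\Big\{-T\sum_{i=\ell+1}^M(\omega_i-\omega_\ell+\rho)-CM^{15}\Big\}.
\]
The sum is at most $C(j^2M^{-1/3}+j\rho)\leq CM^{-1/6}$. Together with \eqref{crosslow}, this proves \eqref{mainlow}.\qed

\section{Proofs of the monotonicity and rigidity lemmas}\label{seclem}

\begin{proof}[Proof of Lemma~\ref{lemcouple}]
We couple two Markov chains, as in the proof of \cite[Lemmas~2.6 and~2.7]{CH}. Each path attempts, at each interior time, to move up by one at rate $q$ and down by one at rate $1$. A move is made if it violates no constraint. The configurations are the order ideals of a finite poset of cells, so the chain is irreducible, and it is reversible for the weights $q^{\rm size}$.

Run both systems with the same clocks, starting from their common maximal configuration. Every constraint bounds the difference of two path values, or compares one value with a floor. Suppose that $\sigma\leq\sigma'+r$ everywhere, with equality at some site. If $\sigma$ can move up there, then so can $\sigma'$. If $\sigma'$ can move down there, then so can $\sigma$. The inequality is thus preserved, and so is the one with the roles exchanged. Any limit law of the pair is the required coupling.
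\end{proof}

The other two lemmas use the exact law of one slice. Fix $t$, and put $\alpha_i=q^{|t|/2+i-1/2}$. By \cite{OR}, the $t$-th diagonal slice has the Schur measure with both specializations equal to $(\alpha_i)$. Its conjugate partition is $(d_i(t))_i$. By \cite{Oko}, the set $\mathcal X=\{d_i(t)-i:i\geq1\}$ is determinantal with kernel
\[
K(x,y)=\sum_{r\geq1}J(x+r)J(y+r),\qquad\text{where}\quad\sum_{l\in\Z}J(l)z^l=\Phi(z)=\prod_{i\geq1}\frac{1+\alpha_iz}{1+\alpha_i/z}.
\]
Since $|\Phi|=1$ on the unit circle, $K$ is an orthogonal projection. The slice is non-empty with probability at most $(\sum_i\alpha_i)^2\leq\e^{-2}q^{|t|}$. So, by symmetry, the least $R$ with $\pi\subseteq[R]^3$ satisfies
\begin{equation}\label{box}
\EE[R;R>L]\leq e^{-c\Lambda}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lemrigid}]
By \eqref{box} and a union bound, it suffices to treat the count $\#(\mathcal X\cap[y,L])$ for fixed $|t|,|y|\leq L$. This count is distributed as a sum of independent Bernoulli variables \cite{HKPV}. By Bernstein's inequality, we need only show that its variance is $O(\Lambda)$. The variance is the sum of $K(x,x')^2$ over $x\in[y,L]$ and $x'\notin[y,L]$. The terms with $|x'|>L$ are bounded by the mean number of points above $L$ and of holes below $-L$, which is $o(1)$ by \eqref{box}.

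For the remaining terms we use the decay of singular values for matrices of low displacement rank (compare \cite{BT}). The identity $\Phi(z/q)=(1+\alpha_1z/q)(1+\alpha_1/z)\Phi(z)$ gives
\[
q^{-l}J(l)=(1+\alpha_1^2/q)J(l)+(\alpha_1/q)J(l-1)+\alpha_1J(l+1).
\]
Substituting this into the definition of $K$ produces a telescoping sum:
\begin{equation}\label{cd}
(q^{-x}-q^{-x'})K(x,x')=\alpha_1\big(J(x)J(x'+1)-J(x+1)J(x')\big).
\end{equation}
Let $w=q^{1/2-y}$. Split $[y,L]$ into $O(\Lambda)$ classes, on each of which $q^{-x}-w\in[r,2r]$ for some $r>0$. Let $G$ be the submatrix of $K$ with rows in one class and columns in $[-L,y)$. Let $A$ and $B$ be the diagonal matrices with entries $q^{-x}-w-3r/2$ on these rows and these columns. Then $\|A\|\,\|B^{-1}\|\leq1/3$, and $AG-GB$ has rank at most two by \eqref{cd}.

It follows that $G-A^iGB^{-i}$ has rank at most $2i$. Since $\|G\|\leq1$, the $(2i+1)$-st singular value of $G$ is at most $3^{-i}$. Hence $\|G\|_{\rm HS}^2\leq3$, and summing over the classes completes the proof.
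\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemtypical}]
Suppose that the core contains a point $x\notin[L]^3$. On the line through $x$, the height is then at least $x_3+\ell$, while its mean is at most $x_3$ by \eqref{box}. This contradicts rigidity, so the shadows lie in $[L]^2$.

Fix $|t|\leq t_*$, and write $g=g(t)$ and $h=h(t)$. We claim that
\begin{equation}\label{mean}
\EE H(t,g-sh)=\frac2{3\pi}s^{3/2}+O(1)\qquad(1\leq s\leq M).
\end{equation}
Write $\Phi(e^{{\rm i}\theta})=e^{{\rm i}\phi(\theta)}$. The function $\phi$ is odd, and
\[
\phi'(\theta)=\sum_i\Big(1-\frac{1-\alpha_i^2}{1+2\alpha_i\cos\theta+\alpha_i^2}\Big)
\]
decreases on $[0,\pi]$. We have $\sum_i\alpha_i\asymp h^3$. Taylor expansion and comparison of sums with integrals give
\[
\phi'(\theta)=g-h^3\theta^2+O(1+h^3\theta^4)\qquad(|\theta|\leq1).
\]
Let $|l-g|\leq Mh$ and $\theta_0=h^{-9/10}$. In the Fourier integral for $J(l)$, the range $|\theta|\geq\theta_0$ contributes $O(h^{-6/5})$ by van der Corput's first derivative test. The same is true of the integral over $\R$ with phase $(g-l)\theta-h^3\theta^3/3$. On $|\theta|\leq\theta_0$, the two phases differ by $O(h^{-9/10})$. Hence
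\[
J(l)=h^{-1}\Ai\big((l-g)/h\big)+O(h^{-6/5}).
\]
On the circle $|z|=e^{1/h}$, each factor of $|\Phi|$ is largest at $z=e^{1/h}$, where $\log\Phi=g/h+O(1)$. Cauchy's estimate thus gives $|J(l)|\leq Ce^{-(l-g)/h}$ for all $l$.

For integer $y$ we have $\EE H(t,y)=\sum_{l>y}(l-y)J(l)^2$, and rounding $y$ changes $H$ by at most one. Since $h\geq M^{41}$, the two estimates for $J$ show that the left side of \eqref{mean} is, up to $O(1)$,
\[
\int_{-s}^\infty(x+s)\Ai(x)^2\,dx=\tfrac13\big(2s^2\Ai^2+2s(\Ai')^2-\Ai\Ai'\big)(-s)=\frac2{3\pi}s^{3/2}+O(1).
\]
This proves the claim.

By \eqref{mean} and \eqref{zeros}, the mean height is at least $\ell+cM^{1/30}$ at $s=\omega_\ell+\rho/4$, and at most $\ell-cM^{1/30}$ at $s=\omega_\ell-\rho/4$. Since $\Lambda=o(M^{1/30})$, rigidity places $d_{\ell+1}(t)-\ell-1$ within $\rho h/4$ of $g-\omega_\ell h$. The shadow of the core in the third direction has path $(d_{\ell+1}-\ell)_+$, so it satisfies the required bound. The other two directions follow by symmetry.
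\end{proof}

\end{document}
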